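\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hG}{\widehat{G}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Sharp bounds on subset sums and products\\ in every dimension and every group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Griffiths proved that $n$ non-zero elements of a finite abelian group have at least $(1/4-o(1))n^2$ subset sums, provided the set of sums has trivial stabiliser. We find the corresponding sharp bound in every dimension $d$, for all groups. Unless a positive proportion of an $n$-element set lies in a translate of a small progression of rank less than $d$, the set can be ordered so as to have at least $(c_d-o(1))n^{d+1}$ subset products. Here $c_d=(\omega_{d-1}/((d+1)\omega_d))^d$, and $\omega_d$ is the volume of the unit ball of $\R^d$. Each constant $c_d$ is optimal. For $d\ge2$, the nearly extremal sets in abelian groups come from the lattice points of ellipsoids.

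These results rest on an analogue of Petty's projection inequality that holds in all groups. It also gives an asymptotically sharp edge-isoperimetric inequality for Cayley graphs, uniform in the group and the generating set.
\end{abstract}

\section{Introduction}

Given a set $A$ of $n$ elements of a group $G$, let
\[
p(A)=\max\big|\{a_1^{\epsilon_1}\cdots a_n^{\epsilon_n}:\ \epsilon_1,\dots,\epsilon_n\in\{0,1\}\}\big|,
\]
where the maximum is over all orderings $a_1,\dots,a_n$ of $A$. If $G$ is abelian then $p(A)$ is the size of the set $\Sigma(A)$ of subset sums. Quadratic lower bounds go back to Erd\H os and Heilbronn \cite{EH} and, in non-abelian groups, to Olson \cite{O}. Improving a theorem of DeVos, Goddyn, Mohar and \v S\'amal \cite{DGMS}, Griffiths found the optimal constant in the abelian case.

\begin{theorem}[Griffiths \cite{G}]\label{griffiths}
If $A$ consists of $n$ non-zero elements of a finite abelian group and $\Sigma(A)$ has trivial stabiliser, then $|\Sigma(A)|\ge(1/4-o(1))n^2$. If also $A\cap(-A)=\emptyset$, then $1/4$ may be replaced by $1/2$.
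\end{theorem}

Finer results in the quadratic range are proved in \cite{BGGH} and, for zero-sum free sets, in \cite{HLZ}. The extremal examples in this range are one-dimensional. A set that is really $d$-dimensional should have at least of the order of $n^{d+1}$ subset sums. This principle underlies the structure theory of Szemer\'edi and Vu \cite{SV} and of Conlon, Fox and Pham \cite{CFP}. Recently Carpenter, Defant and Kravitz \cite{CDK} proved that $|\Sigma(A)|\ge\gamma_d(\eps)n^{d+1}$, for some $\gamma_d(\eps)>0$, whenever $A\subset\R^d$ has at most $(1-\eps)n$ elements in each proper subspace. These works do not identify the constant. We determine it for every $d$, with no assumption on the group.

We first describe the lower-dimensional sets that must be excluded. Let $H$ be a finite subgroup of $G$. Let $u_1,\dots,u_r$ normalise $H$ and satisfy $[u_i,u_j]\in\langle u_{j+1},\dots,u_r\rangle H$ for $i<j$, where $[u,v]=u^{-1}v^{-1}uv$. For positive integers $L_1,\dots,L_r$ we call
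\[
P=\{u_1^{a_1}\cdots u_r^{a_r}h:\ a_j\in\Z,\ |a_j|\le L_j,\ h\in H\}
\]
a \emph{progression} of \emph{rank} $r$ and \emph{volume} $|H|\prod_j(2L_j+1)$. An \emph{$M$-flat} is a translate $gP$ such that $g$ normalises $\langle P\rangle$ and $g^q\in P$ for some $1\le q\le M$. Its rank and volume are those of $P$. An $M$-flat of rank $0$ lies in a subgroup of order at most $M|H|$. A flat of rank $r$ lies in a virtually nilpotent subgroup of Hirsch length at most $r$. In a real vector space it lies in a linear subspace of dimension at most $r$.

An $n$-element set $A$ is \emph{$(d,M)$-spread} if, for each $r<d$, every $M$-flat of rank $r$ and volume at most $Mn^{d+1-r}$ contains fewer than $n/M$ elements of $A\cup A^{-1}$. The exponent is the natural one: in an abelian group, $n$ elements of a progression of rank $r$ and volume $V$ have at most $n^rV$ subset sums.

Let $\omega_d$ be the volume of the unit ball of $\R^d$, with $\omega_0=1$, and put
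\[
\beta_d=\frac{\omega_{d-1}}{\omega_d},\qquad c_d=\Big(\frac{\beta_d}{d+1}\Big)^d.
\]
Thus $c_1=1/4$, $c_2=4/(9\pi^2)$ and $c_3=27/4096$.

\begin{theorem}\label{main}
For every integer $d\ge1$ and every $\eps>0$ there is an $M$ with the following property. If $A$ is a $(d,M)$-spread set of $n\ge M$ elements of any group, then
\[
p(A)\ge(c_d-\eps)n^{d+1}.
\]
If also $A\cap A^{-1}=\emptyset$, then $p(A)\ge(2c_d-\eps)n^{d+1}$.
\end{theorem}

The description of flats given above yields the following at once.

\begin{corollary}\label{hirsch}
If every virtually nilpotent subgroup of Hirsch length less than $d$ contains $o(n)$ elements of $A$, then $p(A)\ge(c_d-o(1))n^{d+1}$. In particular, a set of $n$ points of $\R^d$ with $o(n)$ points in each proper subspace has at least $(c_d-o(1))n^{d+1}$ subset sums.
\end{corollary}

\begin{remark}
Neither constant can be increased. Let $A$ consist of the $n$ points of $\Z^d$ nearest the origin, and write $n=\omega_d\rho^d$. For every unit vector $\xi$ we have
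\[
\sum_{a\in A}\max(\xi\cdot a,0)=(1+o(1))\frac{\omega_{d-1}}{d+1}\rho^{d+1}.
\]
So $\Sigma(A)$ lies in a ball of this radius, which contains $(c_d+o(1))n^{d+1}$ lattice points. Keeping one element of each pair $\pm a\ne0$ asymptotically halves both $n$ and the radius, and gives the constant $2c_d$.
\end{remark}

For $d=1$ we obtain the two constants of Theorem \ref{griffiths} in all groups. That theorem is not formally a special case, since it allows $A$ to lie in a subgroup of order $O(n^2)$. For $d\ge2$, Theorem \ref{main} has content even in $\Z$. For example, a set of $n$ integers with at most $(4/(9\pi^2)-\eps)n^3$ subset sums has a positive proportion of its elements in a homogeneous arithmetic progression of length $O_\eps(n^2)$.

In abelian groups the example in the remark is essentially the only one.

\begin{theorem}\label{stability}
For every $d\ge2$ and $\eps>0$ there is an $M$ with the following property. Let $A$ be a $(d,M)$-spread set of $n\ge M$ elements of an abelian group $G$, with $|\Sigma(A)|\le(c_d+1/M)n^{d+1}$. Then there are a finite abelian group $H$, an ellipsoid $E\subset\R^d$ centred at $0$, and a homomorphism $\pi:\Z^d\times H\to G$ that is injective on $Q=(E\cap\Z^d)\times H$, such that $|A\triangle\pi(Q)|\le\eps n$.
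\end{theorem}

Theorems \ref{main} and \ref{stability} come from an isoperimetric inequality. For a finite set $S\subset G$ write $\la_S(g)=|Sg\setminus S|$.

\begin{theorem}\label{petty}
For every $d\ge1$ and $\eps>0$ there is an $M$ with the following property. Let $S$ and $C$ be finite non-empty subsets of any group, with $|S|\ge M|C|$. Suppose that, for each $r<d$, every $M$-flat of rank $r$ and volume at most $M|S|^{1-r/d}|C|^{r/d}$ contains fewer than $|C|/M$ elements of $C$. Then
\[
\max_{c\in C}\la_S(c)\ge(\beta_d-\eps)|S|^{1-1/d}|C|^{1/d}.
\]
\end{theorem}

\begin{corollary}\label{edge}
Under the same hypotheses, with $M$ large enough, the number of edges leaving $S$ in the Cayley digraph defined by $C$ satisfies
\[
\sum_{c\in C}\la_S(c)\ge\Big(\frac{d\beta_d}{d+1}-\eps\Big)|S|^{1-1/d}|C|^{1+1/d}.
\]
\end{corollary}

Both constants are attained asymptotically when $C$ and $S$ are the sets of lattice points in the balls of radii $\rho$ and $\rho^2$ about $0\in\R^d$. Theorem \ref{petty} is a discrete counterpart of Petty's projection inequality \cite{P2} and Zhang's affine Sobolev inequality \cite{Z}. Its case $d=1$ corresponds to the key Lemma 3.4 of \cite{G}. Inequalities that are uniform over groups, but have non-optimal constants, are due to Coulhon and Saloff-Coste \cite{CSC} and to Tessera and Tointon \cite{TTiso}. For a \emph{fixed} generating set, sharp asymptotics are known in $\Z^d$ \cite{BE} and in groups of polynomial growth \cite{Mu}. A sharp uniform inequality for sumsets in $\Z^d$ is proved in \cite{HKT}.

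Section \ref{deduce} derives Theorem \ref{main} and Corollary \ref{edge} from Theorem \ref{petty}, using the greedy method of \cite{EH,O,G}. Section \ref{prel} contains preparatory lemmas. Theorem \ref{petty} is proved in Section \ref{proofpetty} and Theorem \ref{stability} in Section \ref{proofstab}. The proofs use compactness and give no value of $M$. In the rest of this introduction we collect the known facts that we need.

We write $\la$ for $\la_S$ when $S$ is understood. We have $\la(g^{-1})=\la(g)$ and $\la(gg')\le\la(g)+\la(g')$. Since $\sum_g|S\cap Sg|=|S|^2$, at most $2|S|$ elements $g$ satisfy $\la(g)\le|S|/2$. Writing $T^j$ for the $j$-fold product set of $T$, we therefore have
\begin{equation}\label{sym}
|T^j|\le2|S|\qquad\text{whenever }\la(g)\le|S|/(2j)\text{ for all }g\in T.
\end{equation}

Our main tool is the following part of the fine-scale structure theorem of Tessera and Tointon, which builds on work of Breuillard, Green and Tao \cite{BGT} and of Tao \cite{T}.

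\begin{theorem}[{\cite[Corollaries 1.10 and 2.6]{TT}}]\label{tt}
For every $d'$ there is an integer $\kappa$ with the following property. Let $T=T^{-1}\ni1$ be a finite subset of a group $G$, and suppose $|T^n|\le n^{d'}|T|$ for some $n\ge\kappa$. Then there are integers
\[
\sqrt n/\kappa\le m_0\le n<m_1<\dots<m_l,\qquad \kappa\ge s_0>s_1>\dots>s_l\ge0,
\]
such that, with $m_{l+1}=\infty$, the following objects exist at each \emph{level} $i=0,\dots,l$.
\begin{enumerate}
\item[(a)] A group $\hG$ generated by a symmetric copy of $T$ containing $1$, and a homomorphism $\pi:\hG\to G$ that is the identity on $T$ and is injective on $T^j$ for $j\le m_{i+1}/\kappa$.
\item[(b)] Normal subgroups $H\le\Gamma$ of $\hG$, with $H$ finite and $[\hG:\Gamma]\le\kappa$, such that $\Gamma/H$ is a lattice in a simply connected nilpotent Lie group $N$ of dimension $s=s_i$.
\item[(c)] A progression $P$ that generates $\Gamma$, with subgroup $H$, generators $u_1,\dots,u_s$ and lengths $L_1,\dots,L_s$. It satisfies $P\subset T^{\kappa m_i}$ and $\Gamma\cap T^{jm_i}\subset P^{\kappa j}$ for all $j\ge1$. For $a<b$, each $[u_a^{\pm1},u_b^{\pm1}]$ has the form $u_{b+1}^{z_{b+1}}\cdots u_s^{z_s}h$, with $h\in H$ and $|z_j|\le\kappa L_j/(L_aL_b)$.
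\end{enumerate}
\end{theorem}

In the language of \cite{TT}, $\hG$ is given by the truncated presentation of $\langle T\rangle$, $\Gamma$ is the preimage of the identity component of its Mal'cev--Losert completion, and $P$ is a Lie progression in upper-triangular form. The $u_j$ define a central series of $\Gamma/H$ with $s$ cyclic factors, and $\Gamma/H$ has Hirsch length $s$. Hence they form a Mal'cev basis.

We identify a simply connected nilpotent Lie group $N$ with its Lie algebra $\mathfrak n$ by the exponential map. Lebesgue measure is then a two-sided Haar measure.

\begin{theorem}\label{lie}
Let $N$ be a simply connected nilpotent Lie group of dimension $d\ge1$.
\begin{enumerate}
\item[(i)] (Brunn--Minkowski; see \cite{Po}.) If $X$, $X'$ and $XX'$ are non-empty and measurable, then $\vol(XX')^{1/d}\ge\vol(X)^{1/d}+\vol(X')^{1/d}$.
\item[(ii)] (Guivarc'h \cite{Gu}.) If $N$ is not abelian and $Q$ is a compact neighbourhood of $1$, then $\vol(Q^j)/j^d\to\infty$ as $j\to\infty$.
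\end{enumerate}
\end{theorem}

For a convex body $Z$ let $h_Z(\xi)=\max_{z\in Z}\xi\cdot z$.

\begin{theorem}[Busemann--Petty centroid inequality \cite{P1}]\label{bp}
Let $K=-K$ be a convex body in $\R^d$, and define $Z$ by $h_Z(\xi)=\frac12\int_K|\xi\cdot v|\,dv$. Then $\vol Z\ge c_d(\vol K)^{d+1}$, with equality only if $K$ is an ellipsoid.
\end{theorem}

From now on $d$ is fixed and $\beta=\beta_d$.

\section{Proofs of Theorem \ref{main} and Corollary \ref{edge}}\label{deduce}

Throughout this section we take Theorem \ref{petty} for granted. Let $\eta>0$ be small. Let $M_1$ be an integer that is large in terms of $d$ and $\eta$, so that in particular Theorem \ref{petty} holds with $(\eta,M_1)$ in place of $(\eps,M)$. Let $M$ be large in terms of all these quantities.

\begin{proof}[Proof of Theorem \ref{main}]
Take $b=1$ for the first assertion and $b=2$ for the second. We order $A$ greedily. Let $S_0=\{1\}$. Having chosen $a_1,\dots,a_t$, choose $a_{t+1}\in A_t=A\setminus\{a_1,\dots,a_t\}$ to maximise $\la_{S_t}$, and put $S_{t+1}=S_t\cup S_ta_{t+1}$. Since $|S_n|\le p(A)$, we may assume $|S_n|\le2c_dn^{d+1}$. Let $C_t=A_t$ if $b=1$, and $C_t=A_t\cup A_t^{-1}$ if $b=2$. Then
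\[
|C_t|=b(n-t),\qquad |S_{t+1}|-|S_t|=\max_{c\in C_t}\la_{S_t}(c).
\]

\textbf{Stage 1.} Suppose $t\le n/2$ and $|S_t|<2M_1n$. Let $T=A_t\cup A_t^{-1}\cup\{1\}$ and $j=24M_1$. We claim that $|T^j|\ge4M_1n$. If $T^j=\langle T\rangle$, this holds because $A$ is spread. Otherwise there are elements $g$ of word lengths $0,3,\dots,j-3$. Their translates $gT$ are disjoint subsets of $T^j$, so $|T^j|\ge j|T|/3\ge4M_1n$.

By \eqref{sym} it follows that $|S_{t+1}|\ge(1+1/(2j))|S_t|$. Hence $|S_{t_0}|\ge2M_1n$ for some $t_0=O(M_1\log n)$, and $t_0\le\eta n$.

\textbf{Stage 2.} Let $t_0\le t\le(1-\eta)n$, and define $\tau_t$ by
\[
|S_{t+1}|-|S_t|=\tau_t|S_t|^{1-1/d}|C_t|^{1/d}.
\]
We have $|S_t|\ge M_1|C_t|$ and $|C_t|/M_1\ge n/M$. For $r<d$ we also have
\begin{equation}\label{volumes}
|S_t|^{1-r/d}|C_t|^{r/d}=O_d(n^{d+1-r}).
\end{equation}
As $A$ is spread, Theorem \ref{petty} applies and gives $\tau_t\ge\beta-\eta$. Since $|C_t|/|S_t|\le1/M_1$, and $(1+x)^{1/d}\ge1+(1-\eta)x/d$ for small $x\ge0$, we obtain
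\begin{equation}\label{step}
|S_{t+1}|^{1/d}-|S_t|^{1/d}\ge\frac{1-\eta}{d}\min(\tau_t,\beta+1)\,\big(b(n-t)\big)^{1/d}.
\end{equation}
Summing over $t$ gives
\[
|S_n|^{1/d}\ge\Big(\frac{\beta}{d+1}-O_d(\eta)\Big)b^{1/d}n^{1+1/d}.
\]
Thus $p(A)\ge(bc_d-\eps)n^{d+1}$ when $\eta$ is small enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{edge}]
List $C$ in increasing order of $\la$. For $j\ge\eta|C|$, the first $j$ elements satisfy the hypotheses of Theorem \ref{petty} with parameter $M_1$. So the $j$th element has $\la\ge(\beta-\eta)|S|^{1-1/d}j^{1/d}$. Now sum over $j$.
\end{proof}

\section{Some preliminary lemmas}\label{prel}

Let $N$ be a simply connected nilpotent Lie group, and identify $\mathfrak n$ with $\R^s$ by a basis $e_1,\dots,e_s$. For a function $\Phi$ on $N$, or on any space on which $N$ acts on the right, put
\[
\partial_v\Phi(g)=\frac{d}{dt}\Phi(g\exp tv)\Big|_{t=0},\qquad \nabla\Phi=(\partial_{e_1}\Phi,\dots,\partial_{e_s}\Phi).
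\]
The first lemma is the usual passage from the Brunn--Minkowski inequality to a Sobolev inequality.

\begin{lemma}\label{sobolev}
Suppose $\dim N=d$. Let $Z=-Z$ be a convex body in $\mathfrak n$. Let $\Phi\ge0$ be smooth and compactly supported on $N$, with $\vol\{\Phi>0\}\le V$. Then
\[
\int h_Z(\nabla\Phi)\ge d\Big(\frac{\vol Z}{V}\Big)^{1/d}\int\Phi.
\]
\end{lemma}

\begin{proof}
Let $\Phi_t(g)=\max_{z\in Z}\Phi(g\exp tz)$ for $0<t<1$. These functions are supported in a common compact set, and $\Phi_t=\Phi+th_Z(\nabla\Phi)+O(t^2)$ uniformly. For $y>0$ we have $\{\Phi_t>y\}=\{\Phi>y\}\exp(tZ)$. Theorem \ref{lie}(i) therefore gives
\[
\vol\{\Phi_t>y\}\ge\big(1+td(\vol Z/V)^{1/d}\big)\vol\{\Phi>y\}.
\]
Integrate over $y$ and let $t\to0$.
\end{proof}

The next lemma will be needed when one direction remains discrete in the limit.

\begin{lemma}\label{cyclic}
Let $J$ be a normal subgroup of index $q$ in a group $E$, and let $\chi:J\to\Z$ be an isomorphism. Put $\alpha(g)=\chi(g^q)/q$. For every $y>0$, at most $2qy$ elements $g\in E$ satisfy $0<|\alpha(g)|\le y$.
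\end{lemma}

\begin{proof}
If $\alpha(g)\ne0$ then $g$ commutes with a non-trivial element of $J$, and so lies in the centraliser $E_0$ of $J$. Let $q_0=[E_0:J]$, a divisor of $q$. As $J$ is central in $E_0$, the transfer homomorphism $E_0\to J$ is $g\mapsto g^{q_0}$. So $\alpha$ is a homomorphism on $E_0$, and it extends $\chi$. Its image is $a^{-1}\Z$ for some positive integer $a$, and its kernel has order $q_0/a$. The number in question is thus $2\lfloor ay\rfloor q_0/a\le2qy$.
\end{proof}

For the rest of the paper we work with sequences. Every object may depend on a suppressed index $M\in\mathbb N$, unless it is called \emph{fixed} or \emph{constant}. We fix a non-principal ultrafilter on $\mathbb N$. Limits and the symbols $O$, $o$, $\asymp$ refer to this ultrafilter. An assertion is said to hold if it holds for a set of indices in the ultrafilter, and sequences that are equal in this sense are identified. In particular a bounded sequence of integers is constant, and for positive $x,y$ either $x=O(y)$ or $y=o(x)$. If an estimate holds for every sequence of elements of a sequence of sets, then it holds uniformly on those sets, as one sees by choosing nearly worst elements.

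Let $s$ be constant. Call a basis $e_1,\dots,e_s$ of $\mathfrak n$ \emph{tame} if, for $i<j$, the bracket $[e_i,e_j]$ is a combination of $e_{j+1},\dots,e_s$ with coefficients $O(1)$. Let $\|g\|$ be the Euclidean norm of $\log g\in\R^s$. Define $\mathbf t(g)=(t_1,\dots,t_s)$ by $g=\exp(t_1e_1)\cdots\exp(t_se_s)$.

By the Baker--Campbell--Hausdorff formula, for a tame basis the group law and the map $\mathbf t(g)\mapsto\log g$ are polynomial, with bounded degrees and coefficients. The latter map is triangular with identity linear part. So it has Jacobian $1$, and its inverse also has bounded degree and coefficients. For $\|g\|,\|g'\|=O(1)$ we therefore have
\begin{equation}\label{bch}
\begin{gathered}
\log(gg')=\log g+\log g'+O(\|g\|\|g'\|),\qquad \|[g,g']\|=O(\|g\|\|g'\|),\\
\mathbf t(g)=\log g+O(\|g\|^2).
\end{gathered}
\end{equation}

In the setting of Theorem \ref{tt}, the logarithm and norm of an element of $\Gamma$ are those of its image in $N$.

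\begin{lemma}\label{tame}
In Theorem \ref{tt}, with $d'$ fixed, the basis $e_j=L_j\log u_j$ is tame.
\end{lemma}

\begin{proof}
Since the $u_j$ form a Mal'cev basis, only the size of the coefficients is in question. Suppose, by downward induction on $i$, that $e_{i+1},\dots,e_s$ is a tame basis of the ideal it spans. For $j>i$ we have $u_i^{-1}u_ju_i=[u_i,u_j^{-1}]u_j$. By (c) the commutator has norm $O(1/(L_iL_j))$. So \eqref{bch} gives $\mathrm{Ad}(u_i^{-1})e_j=e_j+O(1/L_i)$. As $\mathrm{Ad}(u_i^{-1})$ is unipotent, its logarithm is a finite series. Hence $\mathrm{ad}(e_i)=-L_i\log\mathrm{Ad}(u_i^{-1})$ is $O(1)$ on this ideal.
\end{proof}

\begin{lemma}\label{folner}
Suppose $\mathfrak n$ is identified with $\R^d$ by a tame basis. For a fixed convex body $Z=-Z$ and a fixed $\eta>0$, there is a fixed smooth compactly supported function $\varphi\ge0$ on $\R^d$ with $\int\varphi=1$ and $\int h_Z(\nabla\varphi)\le\eta$.
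\end{lemma}

\begin{proof}
In exponential coordinates,
\[
\partial_{e_i}=\frac{\partial}{\partial x_i}+\sum_{j>i}p_{ij}(x_1,\dots,x_{j-1})\frac{\partial}{\partial x_j},
\]
where the $p_{ij}$ are polynomials with bounded degrees and coefficients. Take a multiple of $\varphi_0(x_1/b_1,\dots,x_d/b_d)$, where $\varphi_0$ is a fixed bump function and each constant $b_j$ is large in terms of $Z$, $\eta$ and $b_1,\dots,b_{j-1}$.
\end{proof}

\section{Proof of Theorem \ref{petty}}\label{proofpetty}

Consider a sequence of groups $G$ with finite non-empty subsets $S$ and $C$, and put $k=(|S|/|C|)^{1/d}$. For a constant $\tau>0$, call the sequence \emph{$\tau$-critical} if
\begin{enumerate}
\item[I] $k\to\infty$;
\item[II] $\la(c)\le(\tau+o(1))|S|/k$ for all $c\in C$;
\item[III] for each $r<d$, every $O(1)$-flat of rank $r$ and volume $O(|S|/k^r)$ contains $o(|C|)$ elements of $C$.
\end{enumerate}
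Note that $|S|/k^r=|S|^{1-r/d}|C|^{r/d}$. If Theorem \ref{petty} fails for some $\eps<\beta$, then counterexamples for $M=1,2,\dots$ form a $(\beta-\eps)$-critical sequence. So we fix a $\tau$-critical sequence and prove that $\tau\ge\beta$.

We shall first show that, at the scale $k$, the group generated by $C$ is modelled by a nilpotent Lie group of dimension exactly $d$. The function $\la$ then yields a norm on its Lie algebra. We bound the volume of a ball of this norm, and compare it with $|C|$.

Let $T=C\cup C^{-1}\cup\{1\}$. By II and \eqref{sym} there is a constant $\kappa_0>0$ such that
\begin{equation}\label{ball}
|T^j|\le2|S|\qquad\text{for }j\le\kappa_0k.
\end{equation}
Hence $|T^n|\le n^{2d+1}|T|$ for $n=\lceil\sqrt k\rceil$. Apply Theorem \ref{tt} with this $n$. We get $m_0\to\infty$ and $m_0=o(k)$.

\subsection*{Small elements}

For now let $i$ be any level. We use the objects of Theorem \ref{tt} at this level, with $m=m_i$, $q=[\hG:\Gamma]$ and the tame basis of Lemma \ref{tame}. We regard $C$ as a subset of $\hG$ and write $\la(g)$ for $\la(\pi(g))$. The image of a flat under $\pi$ is a flat of the same rank and no greater volume, so III holds in $\hG$ too.

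Each $\gamma\in\Gamma$ is uniquely of the form $u_1^{a_1}\cdots u_s^{a_s}h$ with $a_j=a_j(\gamma)\in\Z$ and $h\in H$. Put
\[
\ell_j=L_j/m,\qquad x(\gamma)=(a_1/\ell_1,\dots,a_s/\ell_s).
\]
Call $\gamma$ \emph{small} if $x(\gamma)=O(1)$, or equivalently if $\|\gamma^m\|=O(1)$. This use of powers to measure short words follows \cite{T}. By \eqref{bch} the small elements form a group $\cB$ of sequences, and on $\cB$ we have
\begin{equation}\label{additive}
x(\gamma)=m\log\gamma+O(1/m),\qquad x(\gamma\gamma')=x(\gamma)+x(\gamma')+O(1/m).
\end{equation}
By (c) and tameness, an element of $\Gamma$ has bounded norm if and only if it lies in $T^{O(m)}$. Thus $\gamma$ is small if and only if $\gamma^m\in T^{O(m)}$. It follows that $\cB$ contains $\Gamma\cap T^{O(1)}$ and is normalised by $T$. So $\cG=T^{O(1)}\cB$ is a group, in which $\cB$ is normal of index $q$.

Call an index $j$ \emph{long} if $\ell_j\to\infty$, \emph{short} if $\ell_j\asymp1$, and \emph{null} if $\ell_j\to0$. Suppose there are $r$ long and $r'$ short indices. If $j$ is null then $a_j=0$ on $\cB$. If $j$ is short then $a_j$ is exactly additive on $\cB$, since by \eqref{additive} the error is an integer and is $o(1)$. The short coordinates therefore define a surjective homomorphism $\chi:\cB\to\Z^{r'}$. Let $\cB_0$ be its kernel.

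\begin{lemma}\label{normal}
The subgroup $\cB_0$ is normal in $\cG$.
\end{lemma}

\begin{proof}
It is generated by $H$, which is normal, and by the elements $u_j^a$ with $j$ long and $a=O(\ell_j)$. Let $g\in\cG$, let $j$ be long, and let $b\ge1$ be constant. Uniformly for $|a|\le b\ell_j$, the short coordinates of $g^{-1}u_j^ag$ are bounded and additive in $a$. They are therefore $a$ times those of $g^{-1}u_jg$. As $\ell_j\to\infty$, they all vanish.
\end{proof}

For each coset of $\Gamma$ that meets $C$, choose an element $c_0$ of $C$ in it. Divide the elements $c$ of $C$ in this coset according to the value of $\chi(c_0^{-1}c)$. This partitions $C$ into a bounded number of \emph{layers}. Each layer lies in a coset of $\cB_0$, and different layers lie in different cosets. Put
\[
V_0=|H|\prod_{j\text{ long}}\ell_j.
\]
Each layer has $O(V_0)$ elements, so $|C|=O(V_0)$.

\begin{lemma}\label{dimension}
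Suppose that $m=O(k)$ and
\begin{equation}\label{box}
|H|\prod_{j=1}^s(k\ell_j)=O(|S|).
\end{equation}
Then $s\ge d$. If moreover $m=o(k)$, then the following hold.
\begin{enumerate}
\item[(i)] We have $s=d$, no index is null, and $|S|\asymp|H|\prod_j(k\ell_j)$.
\item[(ii)] At most one index is short.
\item[(iii)] If one index is short, then a layer containing an element $g$ with $g^q\in\cB_0$ has $o(|C|)$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
From \eqref{box} and $|C|=O(V_0)$ we obtain
\begin{equation}\label{chain}
V_0k^{r+r'}\prod_{j\text{ null}}(k\ell_j)=O(|S|),\qquad |S|=k^d|C|=O(V_0k^d).
\end{equation}
Each $k\ell_j\ge k/m$ is bounded away from $0$. Hence $r+r'\le d$ and $V_0=O(|S|/k^{r+r'})$.

Let $b$ be a large constant. Let $P_0$ be the progression with subgroup $H$, generators $u_j$ for $j$ long, and lengths $\lceil b\ell_j\rceil$. Define $P_1$ in the same way, using both the long and the short indices. These are indeed progressions, because commutators of their generators lie in $\cB_0$ and $\cB$ respectively. Both have volume $O(V_0)$. Since $\cB_0$ and $\cB$ are normal in $\cG$, every $g\in C$ normalises $\langle P_0\rangle$ and $\langle P_1\rangle$. For $b$ large enough, $g^q\in P_1$, the layer of $g$ lies in $gP_0\subset gP_1$, and $g^q\in P_0$ if $g^q\in\cB_0$.

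Take $g$ in a largest layer. Then $gP_1$ is a $q$-flat of rank $r+r'$ containing a positive proportion of $C$. By III we have $r+r'=d$, so $s\ge d$ and $V_0=O(|S|/k^d)$.

Now let $m=o(k)$. Every $k\ell_j$ tends to infinity, so \eqref{chain} gives (i). Form $P_2$ from $P_0$ by adding $g^q$ as a new first generator, of length $1$. This is a progression, since for $j$ long the commutator $[g^q,u_j]$ lies in both $\cB_0$ and $\langle u_{j+1},\dots,u_s\rangle H$. So $gP_2$ is a $q$-flat of rank $r+1$ and volume $O(V_0)$ that contains the largest layer. By III we have $r+1\ge d$, which is (ii). In the situation of (iii), $gP_0$ is a $q$-flat of rank $d-1$, and III applies again.
\end{proof}

\subsection*{The model at scale $k$}

From now on $i$ is the last level with $m_i=o(k)$, and $R=k/m\to\infty$. Since $k=O(m_{i+1})$, we may reduce $\kappa_0$ so that \eqref{ball} holds in $\hG$. For a positive integer $t$, the elements of $\Gamma$ with $|a_j|\le tL_j$ for all $j$ lie in $P^{st+1}\subset T^{\kappa m(st+1)}$. Taking $t$ to be about a small constant times $R$ proves \eqref{box}. So all the conclusions of Lemma \ref{dimension} hold.

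\begin{lemma}\label{top}
The basis $Re_1,\dots,Re_d$ is tame.
\end{lemma}

\begin{proof}
We work in $N$, where real powers are defined. Let
\[
U_\sigma=\{u_1^{a_1}\cdots u_d^{a_d}:a_j\in\R,\ |a_j|\le\sigma L_j\},\qquad D=\{u_1^{a_1}\cdots u_d^{a_d}:0\le a_j<1\},
\]
and $U=U_1$. The left translates of $D$ by $\Gamma/H$ partition $N$. Let $\mu$ be the Haar measure with $\mu(D)=1$, so that $\mu(U_\sigma)=\prod_j(2\sigma L_j)$.

Write $\bar P$ for the image of $P$ in $N$. By tameness $U^2\subset\bar P^bD$ for a constant $b$. As $D\subset U$, induction gives $U^j\subset\bar P^{bj}D$, and so $\mu(U^j)\le|T^{\kappa bjm}|/|H|$. By \eqref{ball} and Lemma \ref{dimension}(i), there is an integer $j_0\asymp R$ with $\mu(U^{j_0})=O(R^d\mu(U))$. Theorem \ref{lie}(i) gives $\mu(U^{j_0})\ge\lfloor j_0/j\rfloor^d\mu(U^j)$. Hence, for a constant $\kappa_1$,
\begin{equation}\label{growth}
\mu(U^j)\le\kappa_1j^d\mu(U)\qquad(1\le j\le j_0).
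\end{equation}

Suppose the lemma is false. Then the largest absolute value of a structure constant of $e_1,\dots,e_d$ is $1/\sigma$, where $\sigma=o(R)$ and $\sigma$ is bounded away from $0$. The basis $\sigma e_1,\dots,\sigma e_d$ is tame. Its structure constants converge to those of a non-abelian nilpotent Lie algebra, with simply connected group $N_\infty$.

Identify $N$ and $N_\infty$ with $\R^d$ by the coordinates $\mathbf t$ for these bases. Then $U_\sigma$ is the cube $Q=[-1,1]^d$, and the group laws converge uniformly on compact sets. So for each fixed $j$ the power $Q^j$, formed in $N_\infty$, is contained in $U_\sigma^{j+1}\subset U^{d\lceil\sigma\rceil(j+1)}$. By \eqref{growth},
\[
\vol(Q^j)/\vol(Q)\le\kappa_1\big(d(j+1)\big)^d\lim(\lceil\sigma\rceil/\sigma)^d.
\]
This contradicts Theorem \ref{lie}(ii).
\end{proof}

We now change coordinates. In all that follows, $\mathfrak n$ is identified with $\R^d$ by the basis $Re_j=k\ell_j\log u_j$, and $\|\cdot\|$, $\nabla$ and $\vol$ refer to this basis. Thus $\mu=\Lambda\vol$, where $\Lambda=\prod_j(k\ell_j)$. Elements of $P$ and of $D$ have norm $O(1/R)$. For small $\gamma$, \eqref{additive} becomes $x(\gamma)=k\log\gamma+o(1)$.

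If $\gamma\in\Gamma$ has bounded norm then $a_j(\gamma)=O(\|\gamma\|RL_j)$, so $\gamma\in P^{O(R\|\gamma\|+1)}$. Using (c) and II we deduce that
\begin{equation}\label{word}
\gamma\in T^{O(k\|\gamma\|+m)},\qquad \la(\gamma)=O\big((\|\gamma\|+1/R)|S|\big).
\end{equation}

\begin{lemma}\label{injective}
For every constant $b$, the map $\pi$ is injective on $T^{\lfloor bk\rfloor}$.
\end{lemma}

\begin{proof}
An element of $\Gamma\cap T^{O(k)}$ is a product of $O(R)$ elements of $P$. By \eqref{bch}, a product of at most a small constant times $R$ such elements has norm at most $1$. So the whole product has bounded norm. There are $O(|H|\Lambda)=O(|S|)$ elements of $\Gamma$ whose norm is below any given constant. Each coset of $\Gamma$ meets $T^q$. It follows that $|T^{O(k)}|=O(|S|)$ in $\hG$, and hence also in $G$.

Suppose $m_{i+1}=O(k)$, and let $i'>i$ be the last level with $m_{i'}=O(k)$. Then $m_{i'}\asymp k$ and $k=o(m_{i'+1})$. The progression at level $i'$ therefore maps injectively into $T^{O(k)}\subset G$, and has $O(|S|)$ elements. This gives \eqref{box} at level $i'$. By Lemma \ref{dimension} we have $s_{i'}\ge d=s_i$, a contradiction. So $k=o(m_{i+1})$, and the lemma follows from (a).
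\end{proof}

\subsection*{A norm on $\R^d$}

The group $\hG$ acts on $G$ by right multiplication through $\pi$, and $H$ acts freely. Let $\Omega$ be the set of $H$-orbits, on which $\Gamma/H$ acts. Give $Y=\Omega\times D$ the product of counting measure and $\mu$. Let $N$ act on $Y$ by
\[
(y,w)g=(y\gamma,w'),\qquad\text{where }wg=\gamma w',\quad\gamma\in\Gamma/H,\quad w'\in D.
\]
This is the usual induced action. It preserves measure because $N$ is unimodular. Define
\[
F(y,w)=\frac{|S\cap y|}{|H|},\qquad W=\int_YF=\frac{|S|}{|H|},\qquad V=\lim\frac{W}{q\Lambda}.
\]
By Lemma \ref{dimension}(i) we have $0<V<\infty$.

\begin{lemma}\label{local}
Let $B\subset\R^d$ be a fixed compact set, regarded as a subset of $N$. Uniformly in $p\in Y$, and for all measurable $\Phi\ge0$ on $Y$,
\[
\int_B\Phi(pg)\,d\mu(g)\le\int_Y\Phi,\qquad \int_BF(pg)\,d\mu(g)\le\Big(\frac1q+o(1)\Big)W.
\]
\end{lemma}

\begin{proof}
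Write $p=(zH,w)$ with $z\in G$. Let $E$ be the set of elements of $\Gamma$ whose images lie in $DBD^{-1}$. By \eqref{word} we have $E\subset T^{O(k)}$. Lemma \ref{injective} shows that the orbits $z\gamma H$, for $\gamma\in E/H$, are distinct. This gives the first inequality. It also bounds the second integral by $|S\cap zE|/|H|$.

Let $X\subset T^q$ be a transversal of $\Gamma$ in $\hG$. By Lemma \ref{injective} the $q$ sets $zEg$, for $g\in X$, are disjoint. Each contains at least $|S\cap zE|-\la(g)$ elements of $S$, and $\la(g)=o(|S|)$. So $|S\cap zE|\le(1/q+o(1))|S|$.
\end{proof}

Let $\Delta(g)=\int_Y|F(pg)-F(p)|\,dp$, a subadditive function on $N$. For $\gamma\in\Gamma$ we have
\[
\sum_{y\in\Omega}\big||S\cap y\gamma|-|S\cap y|\big|\le2\la(\gamma).
\]
So $\Delta(g)$ is at most the maximum of $2\la(\gamma)/|H|$ over those $\gamma$ with image in $DgD^{-1}$. By \eqref{word}, for $g\in N$ and $\gamma\in\Gamma$ of bounded norm,
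\begin{equation}\label{delta}
\Delta(g)=O\big((\|g\|+1/R)W\big),\qquad \Delta(\gamma)\le\frac{2\la(\gamma)}{|H|}+O(W/R).
\end{equation}
Counting pairs of points in each orbit, and using \eqref{word} again, we also find that
\[
\int_YF(1-F)=|H|^{-2}\sum_{h\in H}\la(h)=O(W/R).
\]

We now smooth $F$. Let $\theta_0$ be a fixed smooth probability density supported in the unit ball. Put $\sigma=R^{-1/6}$, $\theta(u)=\sigma^{-d}\theta_0(\sigma^{-1}\log u)$, and
\[
f(p)=\int_NF(pu)\theta(u)\,du,
\]
where $du$ denotes $\vol$. Then $0\le f\le1$, $\int_Yf=W$, and $g\mapsto f(pg)$ is smooth for each $p$. The estimates above give
\begin{equation}\label{indicator}
\|f-F\|_1=o(W),\qquad \int_Yf(1-f)=o(W).
\end{equation}

\begin{lemma}\label{seminorm}
The limit $\nu(v)=\lim\|\partial_vf\|_1/(2W)$ is a finite seminorm on $\R^d$. Every small $\gamma$ satisfies
\[
\nu(x(\gamma))\le k\la(\gamma)/|S|+o(1).
\]
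\end{lemma}

\begin{proof}
Let $j=\lceil k/\sqrt R\rceil$ and $t=j/k\asymp R^{-1/2}$. Let $v=O(1)$ and $g=\exp tv$. We have $f(pg)=\int F(pu)\theta(g^{-1}u)\,du$. Differentiating the kernel gives $\|\partial_v^2f\|_1=O(W/\sigma^2)$. By Taylor's theorem,
\[
t\|\partial_vf\|_1\le\|f(\cdot\,g)-f\|_1+O(t^2W/\sigma^2).
\]
On the other hand, $u^{-1}gu=g[g,u]$, so \eqref{bch} and \eqref{delta} give
\[
\|f(\cdot\,g)-f\|_1\le\int\Delta(u^{-1}gu)\theta(u)\,du\le\Delta(g)+O\big((\sigma t+1/R)W\big).
\]
Each error term is $o(tW)$. Hence
\[
\|\partial_vf\|_1\le\Delta(\exp tv)/t+o(W).
\]
By \eqref{delta} this is $O(W)$. So the seminorms $v\mapsto\|\partial_vf\|_1/(2W)$ are uniformly Lipschitz, and they converge to $\nu$ uniformly on bounded sets.

For small $\gamma$ take $v=k\log\gamma=x(\gamma)+o(1)$. Then $\exp tv$ is the image of $\gamma^j$. By \eqref{delta} we have $\Delta(\gamma^j)\le2j\la(\gamma)/|H|+O(W/R)$. Dividing by $2tW$ completes the proof.
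\end{proof}

The next proof adapts the Euclidean derivation of affine Sobolev inequalities from the centroid inequality; see \cite{P2,HJM}.

\begin{lemma}\label{volume}
The set $K=\{v:\nu(v)\le\tau\}$ is a convex body, and $\vol K\le(\tau/\beta)^dV$. If equality holds then $K$ is an ellipsoid.
\end{lemma}

\begin{proof}
Let $K_0$ be the intersection of $K$ with a fixed ball about $0$. Define $Z$ by $h_Z(\xi)=\frac12\int_{K_0}|\xi\cdot v|\,dv$. Since $\nu$ is homogeneous and at most $\tau$ on $K_0$,
\begin{equation}\label{energy}
\lim\frac1W\int_Yh_Z(\nabla f)=\int_{K_0}\nu\le\frac{d\tau}{d+1}\vol K_0.
\end{equation}

Fix a small $\eta>0$, and take $\varphi$ from Lemma \ref{folner}. Fix a smooth function $\psi$ on $[0,1]$ that vanishes on $[0,\eta]$ and satisfies $0\le\psi'\le1$ and $\psi(z)\ge z-2\eta$. For $p\in Y$ put $\Phi_p(g)=\varphi(g)\psi(f(pg))$. Wherever $f>\eta$ we have
\[
1\le F+|f-F|+f(1-f)/\eta.
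\]
Lemma \ref{local} and \eqref{indicator} therefore give $\mu\{\Phi_p>0\}\le(1/q+o(1))W$, uniformly in $p$. So $\vol\{\Phi_p>0\}\le V+\eta$. By Lemma \ref{sobolev},
\[
d\Big(\frac{\vol Z}{V+\eta}\Big)^{1/d}\int_N\Phi_p\le\int_N\Big(\varphi(g)h_Z(\nabla f(pg))+f(pg)h_Z(\nabla\varphi(g))\Big)\,dg.
\]
Integrating over $p$ and using the invariance of the measure on $Y$, we obtain
\[
d\Big(\frac{\vol Z}{V+\eta}\Big)^{1/d}\int_Y\psi(f)\le\int_Yh_Z(\nabla f)+\eta W.
\]
Since $\psi(z)\ge z(z-2\eta)$, \eqref{indicator} gives $\int_Y\psi(f)\ge(1-2\eta-o(1))W$. Divide by $W$, take the limit, and then let $\eta\to0$. With \eqref{energy} and Theorem \ref{bp} this yields
\[
c_d(\vol K_0)^{d+1}\le\vol Z\le V\Big(\frac{\tau\vol K_0}{d+1}\Big)^d.
\]
Thus $\vol K_0\le(\tau/\beta)^dV$. The ball was arbitrary, so $K$ satisfies the same bound. Being convex with non-empty interior and finite volume, $K$ is bounded. We may therefore take $K_0=K$, and the last assertion follows from the equality case of Theorem \ref{bp}.
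\end{proof}

\subsection*{Counting the elements of $C$}

Let $\R^r\subset\R^d$ be the subspace spanned by the long coordinates. Let $\vol_r$ be Lebesgue measure on its translates, where a point has $\vol_0$ equal to $1$.

\begin{lemma}\label{layer}
Let $C'$ be a layer, let $g\in C'$, and put $z=\lim x(g^q)/q$. Then
\[
\lim|C'|/V_0\le\vol_r\big(K\cap(z+\R^r)\big).
\]
\end{lemma}

\begin{proof}
Put $B=g^{-1}C'$ and $B_j=g^{-j}Bg^j$. By Lemma \ref{normal} these sets lie in $\cB_0$, and
\[
(C')^q=g^qB_{q-1}\cdots B_1B_0.
\]
Every element of $(C')^q$ lies in $\Gamma\cap T^q$, so is small, and has $\la\le(q\tau+o(1))|S|/k$. By Lemma \ref{seminorm} and \eqref{additive}, the set
\[
qz+x(B_0)+\dots+x(B_{q-1})
\]
lies within distance $o(1)$ of $qK$. If $r=0$ this shows that $z\in K$. We are then done, since $|C'|\le|H|=V_0$.

Let $r\ge1$. Each $x(B_j)$ consists of at least $|C'|/|H|$ points of the lattice $\prod_{a\text{ long}}\ell_a^{-1}\Z$. Add to each point a cell of this lattice, which has diameter $o(1)$. The resulting set has $r$-dimensional volume at least $|C'|/V_0$. By the Brunn--Minkowski inequality in $\R^r$, the sum of these $q$ sets has volume at least $q^r|C'|/V_0$. So for every fixed $\eta>0$, the closed $\eta$-neighbourhood of $K$ meets $z+\R^r$ in a set of volume at least $|C'|/V_0$. As $K$ is compact, we may let $\eta\to0$.
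\end{proof}

We claim that $V\le\vol K$. By Lemma \ref{dimension}(ii) there are two cases.

Suppose first that every index is long. Then $V=\lim|C|/(qV_0)$. There are at most $q$ layers, so the claim follows from Lemma \ref{layer}.

Suppose instead that one index $j$ is short, and let $\ell=\lim\ell_j$. Then $V=\lim|C|/(q\ell V_0)$. Let $\zeta(y)$ be the $(d-1)$-dimensional volume of $\{v\in K:v_j=y\}$. As $K$ is symmetric and convex, the Brunn--Minkowski inequality shows that $\zeta$ is even and non-increasing on $[0,\infty)$. (For $d=1$ this is clear.)

Apply Lemma \ref{cyclic} with $E=\cG/\cB_0$ and $J=\cB/\cB_0$. By Lemma \ref{dimension}(iii), the layers with $\alpha=0$ contain $o(|C|)$ elements in all. For any layer, the point $z$ of Lemma \ref{layer} has $z_j=\alpha(g)/\ell$. Therefore
\begin{equation}\label{slices}
\begin{aligned}
q\ell V&\le\sum_{g\in E,\ \alpha(g)\ne0}\zeta(\alpha(g)/\ell)
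=\int_0^\infty\big|\{g\in E:\alpha(g)\ne0,\ \zeta(\alpha(g)/\ell)>t\}\big|\,dt\\
&\le\int_0^\infty q\ell\,\vol_1\{\zeta>t\}\,dt=q\ell\vol K.
\end{aligned}
\end{equation}
The second inequality is Lemma \ref{cyclic}, applied to the symmetric intervals $\{\zeta>t\}$. This proves the claim.

Together with Lemma \ref{volume}, the claim gives
\begin{equation}\label{final}
V\le\vol K\le(\tau/\beta)^dV.
\end{equation}
Since $V>0$ we conclude that $\tau\ge\beta$. This proves Theorem \ref{petty}.\qed

\section{Proof of Theorem \ref{stability}}\label{proofstab}

Suppose the theorem fails for some $d\ge2$ and $\eps>0$, and choose a counterexample $A$ for each $M$. Run the greedy process of Section \ref{deduce} with $b=1$.

Fix $0<\delta<1/2$. Take $\eta$ much smaller than $\delta^2$, and $M_1\ge1/\delta$. If $\tau_t\ge\beta+\delta$ for all $t_0\le t\le\delta n$, then summing \eqref{step} gives
\[
|\Sigma(A)|^{1/d}\ge\Big(\frac{\beta}{d+1}+\frac{\delta^2}{4d}\Big)n^{1+1/d}.
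\]
This is false for large $M$. So for large $M$ there is a $t\le\delta n$ with $\tau_t<\beta+\delta$ and $|S_t|\ge n/\delta$. Now let $\delta$ tend to $0$ slowly with $M$, and put $S=S_t$ and $C=C_t$. This is a $\beta$-critical sequence, since III follows from \eqref{volumes} and the fact that $A$ is spread. Moreover $C\subset A$ and $|C|=(1-o(1))n$.

We apply Section \ref{proofpetty} with $\tau=\beta$. Equality holds throughout \eqref{final}, so $K$ is an ellipsoid by Lemma \ref{volume}.

We claim that every index is long. Otherwise equality holds in \eqref{slices}. Since $K$ is an ellipsoid and $d\ge2$, the length of $\{\zeta>t\}$ is strictly decreasing for $0<t<\zeta(0)$. But the first integrand in \eqref{slices} takes only integer values. The two integrands therefore differ for almost all $t$ in this range, a contradiction.

The group $\hG$ is abelian, because $G$ is abelian and $\pi$ is injective on $T^4$. So $x:\Gamma\to\R^d$ is a homomorphism with kernel $H$. Extend it to $\hG$ by $x(g)=x(g^q)/q$. The extension has a finite kernel $H'$, and its image is a lattice. We may thus identify $\hG$ with $\Z^d\times H'$, in such a way that $x$ is an invertible linear map applied to the first factor.

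For $c\in C$, Lemma \ref{seminorm} applied to $c^q$ gives $\nu(x(c))\le\beta+o(1)$. Hence, for some $\delta'=o(1)$, the set $C$ is contained in
\[
Q=\{g\in\hG:\ x(g)\in(1+\delta')K\}.
\]
This set has the form $(E\cap\Z^d)\times H'$, with $E$ an ellipsoid centred at $0$. As every $\ell_j$ tends to infinity, each of the $q$ cosets of $\Gamma$ contains $(1+o(1))V_0\vol K$ elements of $Q$. Therefore
\[
|Q|=(1+o(1))qV_0V=(1+o(1))|C|.
\]
Every element of $Q$ is the product of an element of $T^q$ and a small element. So $Q\subset T^{O(m)}$ by \eqref{word}, and $\pi$ is injective on $Q$ by Lemma \ref{injective}. Finally, $A$ and $\pi(Q)$ both contain $C$, so $|A\triangle\pi(Q)|=o(n)$. This contradicts the choice of $A$.\qed

\end{document}
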